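\documentclass[11pt]{amsart}
\title{A Fixed Point Free Map with Compact Square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Sph}{\mathbb S}
\newcommand{\id}{\textup{id}}
\newcommand{\TR}{\textup{TR}}
\newcommand{\cut}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\med}{med}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{const}[equation]{Construction}
\newtheorem{notn}[equation]{Notation}
\newtheorem{conj}[equation]{Conjecture}
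\newtheorem{quest}[equation]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\begin{abstract}
We construct a continuous self-map $f$ of the closed unit ball of Hilbert space such that $f^2$ has relatively compact image and $f$ has no fixed points. This disproves the asymptotic fixed point conjecture attributed to Browder. More generally, for each $n\geq 2$, every closed convex subset of a Banach space that is not locally compact carries a map whose $n$th iterate is compact and which has no periodic points of period less than $n$. The map is built from a family of maps parameterized over a circle. We deduce that Horn's coincidence conjecture is false, and that the fixed point indices of the iterates of a map with compact square need not lie in the image of the ghost map.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\parskip 2ex

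\section{Introduction}

Let $D$ be a nonempty closed convex subset of a Banach space and $f\colon D\to D$ a continuous map. We call $f$ \emph{compact} if its image is contained in a compact subset of $D$. Schauder's theorem says that a compact map has a fixed point. If we know only that some iterate $f^n$ is compact, then the same theorem gives a fixed point of $f^k$ for every $k\geq n$, but says nothing about $f$ itself. The central problem of asymptotic fixed point theory is the following conjecture. It grew out of the work of Browder \cite{browder59} and usually carries his name; see \cite{nussbaum,mpn} for its history.

\begin{conj}\label{conj:browder}
If $D$ is bounded and some iterate of $f\colon D\to D$ is compact, then $f$ has a fixed point.
\end{conj}

The conjecture is known under additional hypotheses on $f$. It holds if $f$ is locally compact \cite{browder70,gd}, and Nussbaum proved it for continuously differentiable maps \cite{nussbaum}. Mallet-Paret and Nussbaum later weakened the differentiability hypothesis \cite{mpn}.

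One reason to expect a fixed point comes from cyclic symmetry. The fixed points of $f^p$ correspond to the fixed points of the $C_p$-equivariant Fuller map
\[
\Psi^p(f)(x_1,\dots,x_p)=(f(x_p),f(x_1),\dots,f(x_{p-1}))
\]
\cite{fuller,dold}. If $p$ is prime and $f$ has no fixed points, then $C_p$ acts freely on this set, so its index ought to be divisible by $p$. On the other hand, the index of a compact iterate is $1$. For compact $f$ the divisibility is the mod $p$ theorem of Zabre\u{\i}ko--Krasnosel'ski\u{\i} and Steinlein \cite{zk,steinlein72}. Steinlein related its extension to maps with a compact iterate to estimates for the genus of free $C_p$-spaces \cite{steinlein84}.

This approach asks whether the fixed point invariants of the iterates can be promoted to an equivariant invariant. For a self-map of a finite complex, Malkiewich and Ponto showed that the equivariant invariant, called the Fuller trace, recovers the traces of the iterates \cite{mp}. Williams \cite{williams} showed that the two kinds of invariant come apart for families. His example rotates a necklace of spheres, so that there are no fixed points, and twists the map as a parameter travels around a circle.

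We also use a rotating necklace and a circle of maps, in our case to produce a map whose iterates have indices that come from no equivariant invariant at all. This gives the following theorem.

\begin{thm}\label{thm:main}
Let $n\geq 2$, and let $D$ be a closed convex subset of a Banach space that is not locally compact. There is a continuous map $f\colon D\to D$ such that $f^n$ is compact and none of $f,f^2,\dots,f^{n-1}$ has a fixed point.

In particular, the closed unit ball of $\ell^2$ has a fixed point free self-map with compact square, and Conjecture~\ref{conj:browder} is false.
\end{thm}

The range of periods is optimal by Schauder's theorem. The hypothesis on $D$ is optimal by the result on locally compact maps quoted above. It is satisfied by every closed bounded convex set that is not compact.

We must point out a conflict with the literature. Cauty \cite{cauty} published a Lefschetz--Hopf theorem for maps with a compact iterate which, as we understand its statement, includes Conjecture~\ref{conj:browder}. Theorem~\ref{thm:main} is incompatible with such a statement. We have not examined the proof in \cite{cauty}, and we do not identify a step at which it fails. In view of this conflict, we prove the Hilbert space case from explicit formulas. The only outside result needed for that case is the Tietze extension theorem.

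Horn \cite{horn} conjectured that two commuting self-maps of a compact convex subset of a Banach space must agree at some point. Theorem~\ref{thm:main} disproves this as well.

\begin{cor}\label{cor:horn}
There are a nonempty compact convex set $Q\subset\ell^2$ and continuous maps $A,B\colon Q\to Q$ such that $AB=BA$, $A^3=B^2$, and $A(x)\neq B(x)$ for every $x\in Q$.
\end{cor}

Here is the plan of the construction. We define a fixed point free self-map $T$ of a convex set $X$, together with a compact invariant subset $K$. We then extend $T|_K$ to a family of maps $F_\theta\colon X\to X$ parameterized over the circle $\R/N\Z$, in such a way that every composite
\[
F_{\theta+N-1}\circ\dots\circ F_{\theta+1}\circ F_\theta
\]
carries all of $X$ into $K$. Finally we make $\theta$ part of the state. We unwind the circle to a line, which is contractible, and store that line on a sphere in Hilbert space whose radius shrinks to zero over $K$. No information is lost when the radius vanishes, because the maps $F_\theta$ all agree on $K$. After $N$ steps the state lies in $K$, and the noncompact parameter has disappeared.

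Our construction gives no control on the modulus of continuity of $f$, and so it does not answer the following question.

\begin{quest}
Does Conjecture~\ref{conj:browder} hold for Lipschitz maps?
\end{quest}

\subsection{Organization}

Section two fixes notation and collects the facts we need about convex sets. Section three contains the construction. In section four we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:horn}. In section five we show that the indices of the iterates of our map lie outside the image of the ghost map.

\subsection{Acknowledgments}

The necklace and the circle of maps resemble those in \cite{williams}, although no theorem from that paper is used. The use of a closed line inside a bounded convex set goes back to Klee's construction of fixed point free maps on noncompact convex sets \cite{klee}.

\section{Preliminaries}

In this section we set up notation and explain how to move an example from one convex set to another. All maps are continuous, and countable products carry the product topology. A self-map of any space is called compact if its image is contained in a compact subset of that space.

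\begin{notn}
We write $\med(a,b,c)$ for the median of three real numbers, and we set
\[
\cut{s}=\med(0,s,1),\qquad \cut{\infty}=1.
\]
If $a\leq c$, then $\med(a,b,c)$ is the point of $[a,c]$ nearest to $b$. If each of the three arguments changes by at most $\varepsilon$, then the median changes by at most $\varepsilon$.
\end{notn}

\begin{notn}
Let $H$ be the real Hilbert space $L^2(\R)$ and let $H_1$ be its closed unit ball. For $\theta\in\R$, let $\gamma(\theta)\in H$ be the indicator function of $[\theta,\theta+1]$. This is a unit vector.
\end{notn}

\begin{lem}\label{lem:line}
The function $\gamma\colon\R\to H$ is continuous, and there is a map $\rho\colon H\to\R$ with $\rho\circ\gamma=\id$.
\end{lem}

\begin{proof}
We have $\|\gamma(\theta)-\gamma(\theta')\|^2=2\min(1,|\theta-\theta'|)$. So $\gamma$ is a homeomorphism onto a complete, and hence closed, subset of $H$. Extend its inverse by the Tietze extension theorem.
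\end{proof}

We fix such a map $\rho$ for the rest of the paper.

\begin{df}
A space $Y$ is a \textbf{retract} of a space $D$ if there are maps $\iota\colon Y\to D$ and $\pi\colon D\to Y$ with $\pi\circ\iota=\id$.
\end{df}

\begin{lem}\label{lem:retract}
Let $Y$ be a retract of $D$, let $g\colon Y\to Y$ be a map, and put $f=\iota g\pi$. For each $k\geq1$, if $g^k$ is compact then so is $f^k$, and if $g^k$ has no fixed point then neither does $f^k$.
\end{lem}

\begin{proof}
We have $f^k=\iota g^k\pi$, which gives the first claim. If $f^k(x)=x$, then $g^k(\pi x)=\pi x$, which gives the second.
\end{proof}

The next two results are needed only to pass from Hilbert space to a general convex set.

\begin{thm}[Dugundji \cite{dugundji}]\label{thm:dugundji}
A nonempty closed convex subset of a Banach space is the image of a continuous retraction of that Banach space.
\end{thm}

\begin{thm}[Dobrowolski--Toru\'nczyk \cite{dt}]\label{thm:dt}
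A separable closed convex subset of a Banach space that is not locally compact is homeomorphic to $\ell^2$.
\end{thm}

\section{The main construction}

In this section we define the map that realizes Theorem~\ref{thm:main}. Fix an integer $N\geq 6$ and put $\nu=N-2$. We will eventually take $N=3n$.

\begin{const}[The necklace]\label{const:necklace}
Let $\mathcal N=[0,1]^{\Z/N}$, with the metric given by the supremum norm. We think of a point of $\mathcal N$ as a necklace of $N$ weighted beads. Let $R\colon\mathcal N\to\mathcal N$ be the rotation $(Rz)_i=z_{i-1}$, which is an isometry. For $\theta\in\R$ define $\zeta(\theta)\in\mathcal N$ by
\[
\zeta(\theta)_i=\cut{2-2\operatorname{dist}(i,\theta)},
\]
where the distance is taken in $\R/N\Z$. Then $\zeta$ is continuous and $N$-periodic, and $R\zeta(\theta)=\zeta(\theta+1)$. Let
\[
d(z)=\min_\theta\|z-\zeta(\theta)\|
\]
be the distance to this circle of necklaces, so that $d(Rz)=d(z)$. For $j\geq1$ define
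\[
\phi_j\colon\mathcal N\to[0,1],\qquad \phi_j(z)=\cut{2^{j+1}\nu\, d(z)-1}.
\]
\end{const}

\begin{const}[The map $T$]\label{const:T}
Let $X$ be the space of sequences $x=(z_j,u_j,a_j,b_j)_{j\geq1}$ such that
\[
z_j\in\mathcal N,\qquad \|z_{j+1}-z_j\|\leq 1/\nu,\qquad u_j\in[-3,3],\qquad a_j,b_j\in[0,\infty).
\]
This is a closed convex subset of a countable product of lines. We call $(z_j,u_j,a_j,b_j)$ the \textbf{$j$th level} of $x$, and we call $a_j$ and $b_j$ its \textbf{counters}. When necessary we write $z_j(x)$, $u_j(x)$, and so on.

Put $L_j=150^j$. Let $s\colon\R\to[-1,1]$ be the continuous function of period $4$ that equals $1$ on $[0,1]$, equals $-1$ on $[2,3]$, and is affine on $[1,2]$ and $[3,4]$. For $x\in X$ put
\[
w_j=\cut{\frac{1+u_{j+1}}2},\qquad
\sigma_j=w_j\,s\!\left(\frac{a_j}{L_j}\right)+(1-w_j)\,s\!\left(\frac{b_j}{5L_j}\right).
\]
Define $T\colon X\to X$ by
\begin{align*}
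z_j(Tx)&=Rz_{j+1},\\
u_j(Tx)&=\med\left(-3,\ u_j+6\sigma_j/L_j,\ 3\right),\\
a_j(Tx)&=(a_j+1)\cut{3+u_{j+1}}\phi_j(z_j),\\
b_j(Tx)&=(b_j+1)\cut{3-u_{j+1}}\phi_j(z_j).
\end{align*}
The $j$th level of $Tx$ is a continuous function of levels $j$ and $j+1$ of $x$. Hence $T$ is continuous, and the $j$th level of $T^tx$ depends only on levels $j,\dots,j+t$ of $x$.
\end{const}

Informally, the counters at level $j$ are clocks that drive $u_j$ back and forth between $-3$ and $3$. They are reset by the much slower variable $u_{j+1}$. There are two of them so that one can drive $u_j$ while the other is being reset. Meanwhile the necklaces travel down one level at each step, and a necklace close to the circle $\zeta$ resets both counters as it passes.

\begin{const}[The compact set]\label{const:K}
For integers $j\geq1$ and $t\geq0$ put
\[
m_j=\max(a_j,b_j),\qquad W_j=25L_{j+1}+1,\qquad M_j(t)=W_j+N\max(W_j-t,0).
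\]
Define the \textbf{excess} $e_{j,t}\colon X\to\R$ by
\[
e_{j,t}(x)=m_j(T^tx)-M_j(t).
\]
It is continuous and depends only on the first $j+t$ levels of $x$. Let
\[
K=\{x\in X\mid e_{j,t}(x)\leq0\text{ for all $j\geq1$ and $t\geq0$}\}.
\]
The set $K$ is closed, and on it the counters at level $j$ are bounded by $M_j(0)$. So $K$ is a closed subset of a product of compact intervals, and is compact.

To measure how many of these inequalities a point nearly satisfies, put
\[
\psi_h(x)=\cut{1-\max_{j+t\leq h}e_{j,t}(x)}\quad(h\geq1),\qquad
\lambda(x)=\sum_{h\geq1}\psi_h(x)^h\in[0,\infty].
\]
\end{const}

\begin{lem}\label{lem:lambda}
The function $\lambda\colon X\to[0,\infty]$ is continuous, and $\lambda(x)=\infty$ if and only if $x\in K$. Moreover:
\begin{description}
\item[(i)] If $x\notin K$, then $e_{j,t}(x)\leq1$ whenever $j+t\leq\lceil\lambda(x)\rceil$.
\item[(ii)] If $h$ is an integer and $e_{j,t}(x)\leq0$ whenever $j+t\leq h$, then $\lambda(x)\geq h$.
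\end{description}
\end{lem}

\begin{proof}
The functions $\psi_h$ are continuous, and $1\geq\psi_1\geq\psi_2\geq\dots\geq0$. If $x\in K$, they all equal $1$ at $x$. Then $\lambda(x)=\infty$, and $\lambda$ is continuous at $x$ because it is bounded below by its partial sums. If $x\notin K$, then $\psi_{h_0}(x)<1$ for some $h_0$. On a neighborhood of $x$ we then have $\psi_h\leq\kappa$ for all $h\geq h_0$, where $\kappa<1$ is a constant. The series converges uniformly there, so $\lambda$ is finite and continuous near $x$.

For (i), let $h=\lceil\lambda(x)\rceil$ and suppose that $e_{j,t}(x)>1$ with $j+t\leq h$. Then $\psi_i(x)=0$ for all $i\geq h$, so $\lambda(x)\leq h-1$, which is a contradiction. Statement (ii) is trivial for $h\leq0$, and for $h\geq1$ its hypothesis makes the first $h$ terms of the series equal to $1$.
\end{proof}

\begin{const}[The family over the circle]\label{const:family}
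For $x\in X$ and $j\geq1$ put
\[
r_j(x)=\cut{1+\frac{\lambda(x)+1-j}{\nu}}.
\]
Thus $r_j(x)=1$ for $j\leq\lambda(x)+1$, and $r_j(x)=0$ for $j\geq\lambda(x)+N-1$. For $\theta\in\R$, let $c_\theta(x)$ have the same coordinates $u_j,a_j,b_j$ as $x$, and let its necklaces be
\[
z_j(c_\theta x)_i=\med\big(\zeta(\theta)_i-r_j(x),\ z_j(x)_i,\ \zeta(\theta)_i+r_j(x)\big).
\]
This number lies between $z_j(x)_i$ and $\zeta(\theta)_i$, so it belongs to $[0,1]$. Each argument of the median changes by at most $1/\nu$ when $j$ increases by one. Therefore $c_\theta(x)\in X$. The formula gives
\begin{equation}\label{eq:splice}
z_j(c_\theta x)=
\begin{cases}
z_j(x)&\text{if }j\leq\lambda(x)+1,\\
\zeta(\theta)&\text{if }j\geq\lambda(x)+N-1.
\end{cases}
\end{equation}
Define
\[
F_\theta=T\circ c_\theta\colon X\to X.
\]
By Lemma~\ref{lem:lambda}, the function $(x,\theta)\mapsto F_\theta(x)$ is continuous on $X\times\R/N\Z$. For $x\in K$ we have $c_\theta(x)=x$, and so $F_\theta(x)=Tx$ for every $\theta$.
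\end{const}

\begin{const}[The map $g$]\label{const:g}
Let $\delta=1/(1+\lambda)\colon X\to[0,1]$. This function is continuous and vanishes exactly on $K$. Put $Y=X\times H_1$, and define $g\colon Y\to Y$ by
\[
g(x,v)=
\begin{cases}
(Tx,\ 0)&\text{if }x\in K,\\[2pt]
\big(F_\theta x,\ \delta(F_\theta x)\,\gamma(\theta+1)\big),\quad\theta=\rho\big(v/\delta(x)\big),&\text{if }x\notin K.
\end{cases}
\]
We will check that $g$ is continuous in Theorem~\ref{thm:g}.
\end{const}

\section{Proof of the main theorem}

\subsection{Periodic points and counters}

In this subsection we show that $T$ has no periodic points of small period and that every counter is reset regularly. We begin with the properties of the necklace.

\begin{lem}\label{lem:necklace}
Let $z\in\mathcal N$ and $j\geq1$.
\begin{description}
\item[(i)] For every $\theta$ we have $\phi_j(\zeta(\theta))=0$.
\item[(ii)] If $\phi_{j+1}(z)<1$, then $\phi_j(Rz)=0$.
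\item[(iii)] If $k$ is an integer with $2\leq k\leq\nu-1$ and $\|z-R^kz\|\leq k/\nu$, then $\phi_j(z)=1$.
\end{description}
\end{lem}

\begin{proof}
Statement (i) holds because $d(\zeta(\theta))=0$. If $\phi_{j+1}(z)<1$, then $2^{j+2}\nu\,d(z)<2$. Thus $2^{j+1}\nu\,d(Rz)<1$, which gives (ii).

For (iii), fix $\theta$ and choose $i\in\Z/N$ within $1/2$ of $\theta$. Since $2\leq k\leq N-2$, the distance from $i$ to $\theta+k$ in $\R/N\Z$ is at least $3/2$. So $\zeta(\theta)_i=1$ and $\zeta(\theta+k)_i=0$. It follows that
\[
1=\|\zeta(\theta)-R^k\zeta(\theta)\|\leq2\|z-\zeta(\theta)\|+\frac{\nu-1}{\nu}.
\]
Hence $d(z)\geq1/(2\nu)$, and $2^{j+1}\nu\,d(z)-1\geq2^j-1\geq1$.
\end{proof}

The next lemma says that $u_j$ oscillates unless a necklace interferes. It makes no assumption on the initial values of the counters.

\begin{lem}\label{lem:oscillate}
Let $x\in X$ and $j\geq1$. Suppose that $\phi_j(z_j(T^tx))=1$ for $0\leq t<25L_j$. Then $u_j(T^tx)$ takes each of the values $3$ and $-3$ at some time $0\leq t\leq25L_j$.
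\end{lem}

\begin{proof}
Write $L=L_j$, $a=a_j(x)$ and $b=b_j(x)$. One application of $T$ changes $u_{j+1}$ by at most $6/L_{j+1}=1/(25L)$. So any two values of $u_{j+1}$ during the times $0\leq t\leq25L$ differ by at most $1$. Therefore one of the following holds throughout these times.
\begin{itemize}
\item We have $|u_{j+1}|\leq2$. Then $a_j(T^tx)=a+t$ and $b_j(T^tx)=b+t$.
\item We have $u_{j+1}\geq1$. Then $a_j(T^tx)=a+t$ and $w_j=1$.
\item We have $u_{j+1}\leq-1$. Then $b_j(T^tx)=b+t$ and $w_j=0$.
\end{itemize}
In each case, $\sigma_j(T^tx)$ is a convex combination of the two numbers
\[
s\!\left(\frac{a+t}{L}\right)\qquad\text{and}\qquad s\!\left(\frac{b+t}{5L}\right).
\]

Fix $\varepsilon\in\{1,-1\}$. Every closed interval of length $5$ contains a closed interval of length $1$ on which $s=\varepsilon$. Regarding $t$ as a real variable, we can therefore find a subinterval of $[0,25L]$ of length $5L$ on which the second number equals $\varepsilon$. Inside it we can find an interval $[t_0,t_0+L]$ on which the first number also equals $\varepsilon$.

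Thus $\sigma_j(T^tx)=\varepsilon$ for the $L$ consecutive integers $t$ in $[t_0,t_0+L)$. Each of these steps moves $u_j$ a distance $6/L$ toward $3\varepsilon$, stopping if it arrives. After the last of them, which ends no later than time $25L$, we have $u_j=3\varepsilon$.
\end{proof}

\begin{prop}\label{prop:no periodic}
For $1\leq k\leq N-3$, the map $T^k\colon X\to X$ has no fixed point.
\end{prop}

\begin{proof}
A fixed point of $T$ is fixed by $T^2$, so we may assume that $2\leq k\leq\nu-1$. Suppose that $T^kx=x$. Then $z_j=R^kz_{j+k}$ for every $j$, and so
\[
\|z_j-R^kz_j\|=\|z_{j+k}-z_j\|\leq k/\nu.
\]
By Lemma~\ref{lem:necklace}(iii), $\phi_j(z_j(x))=1$. The same is true with $T^tx$ in place of $x$, since this point is also fixed by $T^k$. By Lemma~\ref{lem:oscillate}, the sequence $u_j(T^tx)$ takes both of the values $\pm3$. But this sequence has period $k$ and changes by at most $6/L_j$ at each step. Choosing $j$ with $L_j>k$ gives a contradiction.
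\end{proof}

\begin{prop}\label{prop:reset}
For every $x\in X$ and $j\geq1$ we have $m_j(Tx)\leq m_j(x)+1$, and
\[
m_j(T^tx)\leq W_j\qquad\text{for all }t\geq W_j.
\]
\end{prop}

\begin{proof}
By the definition of $T$, each counter grows by at most $1$ at each step. This gives the first claim. For the second, replace $x$ by $T^{t-W_j}x$. It then suffices to show that each of $a_j$ and $b_j$ vanishes at some time in $[0,W_j]$.

Suppose first that $\phi_{j+1}(z_{j+1}(T^\tau x))<1$ for some $0\leq\tau<25L_{j+1}$. We have $z_j(T^{\tau+1}x)=Rz_{j+1}(T^\tau x)$, so Lemma~\ref{lem:necklace}(ii) gives $\phi_j(z_j(T^{\tau+1}x))=0$. Both counters at level $j$ then vanish at time $\tau+2\leq W_j$.

Otherwise Lemma~\ref{lem:oscillate} applies at level $j+1$. So $u_{j+1}$ takes the value $-3$ by time $25L_{j+1}$, and $a_j$ vanishes one step later. It also takes the value $3$ by that time, and $b_j$ vanishes one step later.
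\end{proof}

\subsection{Iterating the family}

In this subsection we show that $N$ consecutive members of the family carry $X$ into $K$. Applying $c_\theta$ can postpone a reset, but only by a bounded number of steps. The bounds $M_j(t)$ were chosen to absorb this delay, in the following sense.

\begin{lem}\label{lem:slack}
Let $y\in X$, $j\geq1$ and $t\geq0$. If $e_{j,t+1}(y)\leq1$, then $e_{j,t}(T^ky)\leq0$ for $1\leq k\leq N$. In particular, $T(K)\subset K$.
\end{lem}

\begin{proof}
We must show that $m_j(T^{t+k}y)\leq M_j(t)$. If $t\geq W_j$, this follows from Proposition~\ref{prop:reset}. If $t<W_j$, then $M_j(t)=M_j(t+1)+N$, and so
\[
m_j(T^{t+k}y)\leq m_j(T^{t+1}y)+k-1\leq M_j(t+1)+k\leq M_j(t).
\]
The last statement is the case $k=1$.
\end{proof}

\begin{prop}\label{prop:family}
Let $x\in X$ and $\theta\in\R$, and put $y=c_\theta(x)$. Then
\begin{description}
\item[(i)] $c_{\theta+1}(Ty)=Ty$, and
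\item[(ii)] $T^Ny\in K$.
\end{description}
\end{prop}

\begin{proof}
If $x\in K$, then $y=x$ and both statements follow from $T(K)\subset K$. So assume that $x\notin K$, and put $h=\lceil\lambda(x)\rceil$. By \eqref{eq:splice}, the points $x$ and $y$ have the same first $h$ levels. Lemma~\ref{lem:lambda}(i) therefore gives $e_{j,t}(y)=e_{j,t}(x)\leq1$ whenever $j+t\leq h$. By Lemma~\ref{lem:slack},
\begin{equation}\label{eq:low}
e_{j,t}(T^ky)\leq0\qquad\text{whenever }j+t\leq h-1\text{ and }1\leq k\leq N.
\end{equation}

To prove (i), take $k=1$ in \eqref{eq:low}. Lemma~\ref{lem:lambda}(ii) gives $\lambda(Ty)\geq h-1\geq\lambda(x)-1$, and hence $r_j(Ty)\geq r_{j+1}(x)$ for every $j$. Therefore
\[
\|z_j(Ty)-\zeta(\theta+1)\|=\|z_{j+1}(y)-\zeta(\theta)\|\leq r_{j+1}(x)\leq r_j(Ty).
\]
So the medians defining $c_{\theta+1}(Ty)$ change no coordinate of $Ty$.

To prove (ii), we must show that $e_{j,t}(T^Ny)\leq0$ for all $j$ and $t$. For $j+t\leq h-1$ this is \eqref{eq:low} with $k=N$. Suppose that $j+t\geq h$. Then $j+t+N-1\geq\lambda(x)+N-1$, so \eqref{eq:splice} gives
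\[
z_j(T^{t+N-1}y)=R^{t+N-1}z_{j+t+N-1}(y)=\zeta(\theta+t+N-1).
\]
By Lemma~\ref{lem:necklace}(i), both counters at level $j$ vanish at the next step. Thus $m_j(T^{t+N}y)=0$, and $e_{j,t}(T^Ny)=-M_j(t)\leq0$.
\end{proof}

We can now put these results together.

\begin{thm}\label{thm:g}
The function $g\colon Y\to Y$ of Construction~\ref{const:g} is continuous. The image of $g^N$ is contained in the compact set $K\times\{0\}$, and $g^k$ has no fixed point for $1\leq k\leq N-3$.
\end{thm}

\begin{proof}
Continuity on the open set $(X\setminus K)\times H_1$ is clear from the formula. For $x\in K$ and any $\theta$, we have $F_\theta x=Tx\in K$ and $\delta(F_\theta x)=0$. So for every $(x,v)\in Y$, whether or not $x$ lies in $K$, there is some $\theta\in\R$ with
\begin{equation}\label{eq:g}
g(x,v)=\big(F_\theta x,\ \delta(F_\theta x)\,\gamma(\theta+1)\big).
\end{equation}
Now let $(x,v)$ tend to $(x_0,v_0)$, where $x_0\in K$. The family $F$ is continuous on $X\times\R/N\Z$, the circle is compact, and $F_\theta x_0=Tx_0$ for all $\theta$. Hence $F_\theta x$ tends to $Tx_0$ uniformly in $\theta$. The second coordinate of \eqref{eq:g} has norm $\delta(F_\theta x)$, which tends to $\delta(Tx_0)=0$. So $g(x,v)$ tends to $(Tx_0,0)=g(x_0,v_0)$, and $g$ is continuous.

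Next fix $(x,v)$, choose $\theta$ as in \eqref{eq:g}, and put $y=c_\theta(x)$. Applying Proposition~\ref{prop:family}(i) to $x$, then to $Ty$, then to $T^2y$, and so on, shows that $c_{\theta+k}(T^ky)=T^ky$ for all $k\geq1$. We claim that
\begin{equation}\label{eq:iterates}
g^k(x,v)=\big(T^ky,\ \delta(T^ky)\,\gamma(\theta+k)\big)\qquad\text{for all }k\geq1.
\end{equation}
The case $k=1$ is \eqref{eq:g}. Assume the formula for $k$. If $T^ky\in K$, then $g^{k+1}(x,v)=(T^{k+1}y,0)$ and $\delta(T^{k+1}y)=0$, as required. If $T^ky\notin K$, then the parameter used at the next step is $\rho(\gamma(\theta+k))=\theta+k$, and $F_{\theta+k}(T^ky)=T^{k+1}y$. This proves \eqref{eq:iterates}.

By Proposition~\ref{prop:family}(ii) and \eqref{eq:iterates}, the point $g^N(x,v)$ lies in $K\times\{0\}$. Finally, a periodic point of $g$ lies in the image of $g^N$, and hence in $K\times\{0\}$. On this set $g$ acts by $T$, so the last claim follows from Proposition~\ref{prop:no periodic}.
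\end{proof}

\subsection{A Hilbert space example}

The space $Y$ is convex, but it was not given as a subset of a Banach space. We now transport the example.

\begin{lem}\label{lem:hilbert}
The space $Y$ is a retract of $\ell^2$ and of the closed unit ball of $\ell^2$.
\end{lem}

\begin{proof}
List the real coordinates of a point $x\in X$ as $x^1,x^2,\dots$, so that $X\subset\R^\N$. There is a retraction $P\colon\R^\N\to X$, defined as follows. Move each of $u_j$, $a_j$, $b_j$, and each coordinate of $z_1$, to the nearest point of its allowed interval. Once the new value of $z_j$ has been found, move the $i$th coordinate of $z_{j+1}$ to the nearest point of
\[
[0,1]\cap\big[(z_j)_i-1/\nu,\ (z_j)_i+1/\nu\big].
\]
Let $P'\colon H\to H_1$ be the radial retraction.

Identify $\ell^2$ with the Hilbert sum $\bigoplus_{k\geq0}H$, and define $\iota\colon Y\to\ell^2$ and $\pi\colon\ell^2\to Y$ by
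\begin{align*}
\iota(x,v)&=\big(v/2,\ \gamma(x^1)/4,\ \gamma(x^2)/8,\ \dots\big),\\
\pi(v_0,v_1,v_2,\dots)&=\big(P(\rho(4v_1),\rho(8v_2),\dots),\ P'(2v_0)\big).
\end{align*}
The map $\iota$ is a uniformly convergent sum of continuous maps, and its image lies in the unit ball. The map $\pi$ is continuous because each of its coordinates is. By Lemma~\ref{lem:line}, $\pi\circ\iota=\id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N=3n$. By Theorem~\ref{thm:g}, the $n$th iterate of $g^3$ is compact, and its $k$th iterate has no fixed point for $1\leq k\leq n-1$. By Lemma~\ref{lem:retract}, it suffices to show that $Y$ is a retract of $D$. For $\ell^2$ and its unit ball this is Lemma~\ref{lem:hilbert}.

In general, since $D$ is not locally compact, it contains a bounded sequence with no convergent subsequence. The closed convex hull $D_0\subset D$ of this sequence is separable, bounded and not compact. Every neighborhood of a point of $D_0$ contains a homothetic copy of $D_0$, so $D_0$ is not locally compact. By Theorem~\ref{thm:dt}, it is homeomorphic to $\ell^2$, and by Theorem~\ref{thm:dugundji}, it is a retract of $D$. Lemma~\ref{lem:hilbert} now shows that $Y$ is a retract of $D$.
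\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:horn}]
Let $f\colon\ell^2\to\ell^2$ be a fixed point free map with compact square, and let $Q$ be the closed convex hull of $f^2(\ell^2)$. Then $Q$ is compact, and $f^2$ and $f^3$ restrict to self-maps $A$ and $B$ of $Q$. These commute and satisfy $A^3=B^2$. If $A(x)=B(x)$, then $f^2(x)$ is a fixed point of $f$, which is impossible.
\end{proof}

\section{Indices of Iterates and the Ghost Map}

In this section we compare our example with the periodic point invariants of \cite{mp,williams}. We first recall the relevant definitions.

\begin{df}
The \textbf{ghost map} is the homomorphism
\[
\prod_{d\geq1}\Z\to\prod_{k\geq1}\Z,\qquad (o_d)_{d\geq1}\mapsto\Big(\sum_{d\mid k}d\,o_d\Big)_{k\geq1}.
\]
\end{df}

Under the tom Dieck splitting, this is the effect on $\pi_0$ of the ghost map $\TR(\Sph)\to\prod_{k\geq1}\Sph$ out of topological restriction homology. For a self-map of a finite complex, the Fuller traces give a class in the source whose image is the sequence of Lefschetz numbers of the iterates \cite{mp}. This recovers the congruences of Dold \cite{dold}.

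\begin{df}
Let $f\colon\ell^2\to\ell^2$ be a map such that each iterate is either compact or fixed point free. The \textbf{index sequence} of $f$ is $(i_k)_{k\geq1}$, where $i_k=0$ if $f^k$ has no fixed point, and otherwise $i_k$ is the Leray--Schauder degree of $\id-f^k$ on an open ball about the origin containing the closure of the image of $f^k$.
\end{df}

\begin{thm}\label{thm:ghost}
Let $f\colon\ell^2\to\ell^2$ be the map of Theorem~\ref{thm:main}. Its index sequence is given by $i_k=0$ for $k<n$ and $i_k=1$ for $k\geq n$. This sequence is not in the image of the ghost map.
\end{thm}

\begin{proof}
For $k<n$ there are no fixed points. For $k\geq n$, the compact maps $tf^k$ with $0\leq t\leq1$ have no fixed points on the boundary of the ball, so $i_k=1$ by homotopy invariance of the degree. Every sequence in the image of the ghost map satisfies $i_p\equiv i_1\pmod p$ for each prime $p$. Our sequence violates this for every prime $p\geq n$.
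\end{proof}

Taking $n=2$, we see that the mod $p$ theorem fails for every prime $p$ if compactness of $f$ is replaced by compactness of $f^2$.

\begin{rmk}
The circle of necklaces can be seen among the periodic points. Let $x(\theta)\in X$ have $z_j=\zeta(\theta)$, $u_j=3$ and $a_j=b_j=0$ at every level. Then $Tx(\theta)=x(\theta+1)$, and $x(\theta)\in K$. When $n=2$ we have $N=6$, so these points give a circle of points of period two, which $f$ rotates by half a turn.
\end{rmk}

In \cite{williams}, a circle of maps produces an element of the kernel of the ghost map on $\pi_1$. Here a circle of maps produces a nonzero element of its cokernel on $\pi_0$.

\begin{thebibliography}{MPN08}

\bibitem[Bro59]{browder59}
F.~E. Browder, \emph{On a generalization of the Schauder fixed point theorem}, Duke Math. J. \textbf{26} (1959), 291--303.

\bibitem[Bro70]{browder70}
F.~E. Browder, \emph{Asymptotic fixed point theorems}, Math. Ann. \textbf{185} (1970), 38--60.

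\bibitem[Cau17]{cauty}
R.~Cauty, \emph{Un th\'eor\`eme de Lefschetz--Hopf pour les fonctions \`a it\'er\'ees compactes}, J. Reine Angew. Math. \textbf{729} (2017), 1--27.

\bibitem[Dol83]{dold}
A.~Dold, \emph{Fixed point indices of iterated maps}, Invent. Math. \textbf{74} (1983), 419--435.

\bibitem[DT81]{dt}
T.~Dobrowolski and H.~Toru\'nczyk, \emph{Separable complete ANR's admitting a group structure are Hilbert manifolds}, Topology Appl. \textbf{12} (1981), 229--235.

\bibitem[Dug51]{dugundji}
J.~Dugundji, \emph{An extension of Tietze's theorem}, Pacific J. Math. \textbf{1} (1951), 353--367.

\bibitem[Ful67]{fuller}
F.~B. Fuller, \emph{An index of fixed point type for periodic orbits}, Amer. J. Math. \textbf{89} (1967), 133--148.

\bibitem[GD03]{gd}
A.~Granas and J.~Dugundji, \emph{Fixed point theory}, Springer Monographs in Mathematics, Springer, New York, 2003.

\bibitem[Hor70]{horn}
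W.~A. Horn, \emph{Some fixed point theorems for compact maps and flows in Banach spaces}, Trans. Amer. Math. Soc. \textbf{149} (1970), 391--404.

\bibitem[Kle55]{klee}
V.~L. Klee, \emph{Some topological properties of convex sets}, Trans. Amer. Math. Soc. \textbf{78} (1955), 30--45.

\bibitem[MP18]{mp}
C.~Malkiewich and K.~Ponto, \emph{Periodic points and topological restriction homology}, arXiv:1811.12871.

\bibitem[MPN08]{mpn}
J.~Mallet-Paret and R.~D. Nussbaum, \emph{Asymptotic fixed point theory and the beer barrel theorem}, J. Fixed Point Theory Appl. \textbf{4} (2008), 203--245.

\bibitem[Nus72]{nussbaum}
R.~D. Nussbaum, \emph{Some asymptotic fixed point theorems}, Trans. Amer. Math. Soc. \textbf{171} (1972), 349--375.

\bibitem[Ste72]{steinlein72}
H.~Steinlein, \emph{Ein Satz \"uber den Leray--Schauderschen Abbildungsgrad}, Math. Z. \textbf{126} (1972), 176--208.

\bibitem[Ste84]{steinlein84}
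H.~Steinlein, \emph{On the theorems of Borsuk--Ulam and Ljusternik--Schnirelmann--Borsuk}, Canad. Math. Bull. \textbf{27} (1984), 192--204.

\bibitem[Wil25]{williams}
L.~Williams, \emph{Comparing periodic point invariants for parameterized families of maps}, arXiv:2508.18339.

\bibitem[ZK71]{zk}
P.~P. Zabre\u{\i}ko and M.~A. Krasnosel'ski\u{\i}, \emph{Iterations of operators and fixed points}, Dokl. Akad. Nauk SSSR \textbf{196} (1971), 1006--1009.

\end{thebibliography}

\end{document}
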